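\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}_N}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\indc}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}

\title{Vanishing conductivity of planar random walk traces\\ and Gaussian free field level sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
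\maketitle

\begin{abstract}
We study the trace of simple random walk on the two-dimensional torus of side~$N$ as an electrical network. We prove that, when the walk has visited any fixed proportion of the sites, however close to one, the resistance between macroscopically separated sets is at least $\exp((\log N)^{1/2-o(1)})$. The same bound holds for level sets of the planar Gaussian free field. Random walk on these sets therefore has vanishing diffusivity, in contrast to dimensions $d\geq3$. Both results follow from a mixing law: if the conductances are a function of the free field, then the effective conductance is approximately their geometric mean, for contrasts as large as $\exp((\log N)^{1/2-o(1)})$. The proof is a renormalization argument in which planar duality is applied at every scale. Duality requires a gap between consecutive scales, which the free field does not have. We produce one by an inclusion--exclusion argument based on analyticity.
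\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Conduction in random walk traces and level sets}

We consider simple random walk on the torus $\T:=(\Z/N\Z)^2$ and ask how well the set of sites it has visited conducts electricity. Let $S_t$ be the set of sites visited in the first $\lfloor tN^2\log N\rfloor$ steps. On this time scale the trace has positive density: the expected proportion of unvisited sites tends to $e^{-\pi t/2}$~\cite{Cox}.

A closely related family of sets comes from the Gaussian free field~$\phi$ on~$\T$. This is the centered Gaussian field with zero spatial average and covariance $(-\Delta)^{-1}$, where $\Delta f(x):=\sum_{y\sim x}(f(y)-f(x))$. Its variance is $v:=\E[\phi(0)^2]=\frac1{2\pi}\log N+O(1)$. The level set
\[
\Lambda_h:=\bigl\{x\in\T:\phi(x)\geq-h\sqrt v\bigr\}
\]
has expected density $\Phi(h)$, where $\Phi$ is the standard normal distribution function.

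Given $S\subseteq\T$, we place a unit resistor on each edge with both endpoints in~$S$. The energy, and the effective resistance between disjoint sets $A,A'\subseteq\T$, are defined by
\[
\cE_S(f):=\sum_{\{x,y\}\subseteq S,\ x\sim y}(f(x)-f(y))^2,
\qquad
\cR_S(A,A')^{-1}:=\min\bigl\{\cE_S(f):f|_A=0,\ f|_{A'}=1\bigr\}.
\]
We measure macroscopic conduction by
\[
\mathsf R_\delta(S):=\min\bigl\{\cR_S(A,A'):\dist(A,A')\geq\delta N\bigr\},
\qquad\delta\in(0,\tfrac14].
\]
This quantity is decreasing in~$S$. For the full torus it is bounded above and below uniformly in~$N$.

In dimensions $d\geq3$, the analogues of $S_t$ and $\Lambda_h$ behave on large scales like the full lattice, as supercritical Bernoulli percolation does. Procaccia and Shellef~\cite{PS} proved that a trace of any positive density has mixing time at most $N^2$, up to an iterated logarithm. Procaccia, Rosenthal and Sapozhnikov~\cite{PRS} proved a quenched invariance principle, with positive diffusivity, on random interlacements and on sufficiently dense level sets of the free field. In the plane, the level sets are still well connected: Ding and Li~\cite{DL} showed that they cross macroscopic annuli by paths of length $N^{1+o(1)}$. To our knowledge, it was not known whether $\mathsf R_\delta(S_t)$ or $\mathsf R_\delta(\Lambda_h)$ stays bounded, even when $t$ and $h$ are so large that almost all sites are present.

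\subsection{Stretched exponential growth of the resistance}

We show that these resistances diverge for every $t$ and $h$, faster than any power of $\log N$.

\begin{theoremA}[Resistance of the trace]\label{t.trace}
For every $t\in(0,\infty)$ and $\delta\in(0,\frac14]$,
\begin{equation}\label{e.trace}
\lim_{N\to\infty}\P\biggl[\mathsf R_\delta(S_t)\geq\exp\biggl(\frac{(\log N)^{1/2}}{(\log\log N)^{10}}\biggr)\biggr]=1.
\end{equation}
If $t$ depends on $N$ and $t=o(\log\log N)$, then, for every $\beta>0$,
\begin{equation}\label{e.trace.two}
\lim_{N\to\infty}\P\Bigl[\mathsf R_\delta(S_t)\geq\exp\bigl((\log N)^{1/2-\beta}\bigr)\Bigr]=1.
\end{equation}
\end{theoremA}

The second statement includes traces whose density tends to one. We deduce Theorem~\ref{t.trace} from the corresponding result for the free field.

\begin{theoremA}[Resistance of level sets]\label{t.level}
There exists $c>0$ and, for every $\delta\in(0,\frac14]$, a constant $C(\delta)<\infty$ such that, if $N\geq C$ and $0\leq h\leq(\frac18\log\log N)^{1/2}$, then
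\[
\P\biggl[\mathsf R_\delta(\Lambda_h)\geq\exp\biggl(\frac{ce^{-2h^2}(\log N)^{1/2}}{(\log\log N)^9}\biggr)\biggr]\geq1-\frac C{\log\log N}.
\]
\end{theoremA}

These bounds rule out a planar version of the invariance principle of~\cite{PRS}. Let $(Y_\tau)$ be the walk which crosses each edge of $S$ at rate one, and let $\mathbf P^S_x$ be its law when started at~$x$. As we check in Remark~\ref{r.walk},
\begin{equation}\label{e.frozen}
\frac1{N^2}\sum_{x\in S}\mathbf P^S_x\bigl[\dist(Y_\tau,x)\geq2\delta N\bigr]\leq\frac{C\tau}{\delta^2N^2\,\mathsf R_\delta(S)}.
\end{equation}
Thus a walk started at a typical point of $S_t$ or $\Lambda_h$ is unlikely to be macroscopically displaced at time $N^2\exp((\log N)^{1/2-\beta})$. The walk on $\Z^2$ and the field with zero boundary values are treated in Remark~\ref{r.variants}.

We expect that the exponent $\frac12$ is sharp. We prove only the lower bound on the resistance, and leave a matching upper bound open.

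\subsection{The geometric mean law at high contrast}

We prove Theorem~\ref{t.level} by filling the complement of the level set with a poor conductor and computing the conductance of the resulting medium. Let $D$ be the rectangle $\{0,\dots,W\}\times\{0,\dots,H\}$, regarded as a subset of~$\T$. Given conductances $a_{xy}$ on its edges, set
\[
\cC_D(a):=\min\biggl\{\sum_{\{x,y\}\subseteq D,\ x\sim y}a_{xy}(f(x)-f(y))^2:\ f(0,\cdot)=0,\ f(W,\cdot)=1\biggr\}.
\]
For unit conductances, $\cC_D(1)=(H+1)/W$. From now on we write
\[
n:=\log N.
\]

\begin{theoremA}[Geometric mean law]\label{t.mixing}
There exists $C<\infty$ and, for every $\delta\in(0,\frac14]$, a number $N_0(\delta)$ such that the following holds. Let $N\geq N_0$, let $W,H\in[\delta N,N/2]$ and $\lambda\in[1,n^{1/2}(\log n)^{-8}]$, and let $F\in C^2(\R)$ satisfy
\begin{equation}\label{e.F}
|F'|\leq\lambda n^{-1/2}\qquad\text{and}\qquad|F''|\leq\lambda n^{-1}.
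\end{equation}
If $\log a_{xy}$ lies between $F(\phi(x))$ and $F(\phi(y))$ for every edge of~$D$, then
\begin{equation}\label{e.mixing}
\E\biggl[\,\biggl|\log\frac{\cC_D(a)}{\cC_D(1)}-\E\bigl[F(\phi(0))\bigr]\biggr|\,\biggr]\leq\frac{C\lambda^2(\log n)^8}{n^{1/2}}.
\end{equation}
\end{theoremA}

The basic example is $F=\lambda f(\cdot/\sqrt v)$ for a fixed smooth function~$f$. The main term is then of order~$\lambda$, and the error is of lower order as long as $\lambda\ll n^{1/2}(\log n)^{-8}$.

For instance, give conductance $\theta$ to the edges in $\Lambda_h$ and conductance one to all others. Approximating a step function from above and below, we obtain, for fixed~$h$,
\begin{equation}\label{e.Lichtenecker}
\frac{\cC_D(a)}{\cC_D(1)}=\theta^{\Phi(h)+o(1)}\quad\text{in probability,}\qquad\text{for }\ 2\leq\theta\leq\exp\bigl(n^{1/2}(\log n)^{-9}\bigr).
\end{equation}
This is Lichtenecker's logarithmic mixing rule~\cite{Lich}, and it explains Theorem~\ref{t.level}: the minority phase reduces the conductance by the factor $\theta^{1-\Phi(h)}$, however small its volume fraction.

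\subsection{Overview of the proofs}

The argument has three parts.

\begin{enumerate}
\item \textbf{Deterministic estimates (Section~\ref{s.det}).} We estimate the response of the logarithm of the conductance to a multiplicative change of the coefficient. The estimates involve only the normalized energy measure of the current medium, and are independent of its contrast.

\item \textbf{Renormalization (Section~\ref{s.RG}).} We write $\phi$ as a sum of independent layers $\xi_0,\xi_1,\dots$ at decreasing length scales, and let $\psi_j$ be the conditional expectation of $F(\phi)$ given $\xi_0,\dots,\xi_j$. We show that the media $e^{\psi_j}$ and $e^{\psi_{j+1}}$ have nearly the same conductance. Summing over $j$ gives Theorem~\ref{t.mixing}.

\item \textbf{Level sets and traces (Section~\ref{s.resistance}).} We combine the potentials of finitely many rectangles into cutoff functions, which gives Theorem~\ref{t.level}. A stochastic domination of Lupu and Zhai then gives Theorem~\ref{t.trace}.
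\end{enumerate}

The second part is the main one. To leading order, $\psi_{j+1}-\psi_j=s\,\xi_{j+1}$, where the slope $s$ is determined by much coarser layers and has size at most $\ep:=\lambda n^{-1/2}$. There are about $n$ steps. An expansion in $\ep$ with a remainder of order $\ep^m$ would thus give a total error $n\ep^m$, and no fixed $m$ reaches the exponent~$\frac12$. We need a cancellation to all orders.

If $\xi_{j+1}$ were separated from the coarser layers by a gap in scale, the cancellation would follow from Keller--Dykhne duality: the field $e^{s\xi_{j+1}}$ has the same law as its reciprocal, so it homogenizes to one. There is no such gap, and deleting a layer to make one costs too much. We instead switch each of the preceding $p\asymp\log n$ layers on or off, and take the alternating sum over the $2^p$ choices. By analyticity, this sum is of order $2^{-p}$. Every term except one has a layer switched off, so it has a gap and is negligible by duality. The remaining term is the one we want, and it must be negligible too.

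\subsection{Comparison to previous works}

The electrical properties of random walk traces on general graphs were studied in~\cite{BGL,BGS}. The second paper discusses the planar walk stopped at distance~$r$, with the conductance measured to distance~$r/2$. Its general bounds concern the expected conductance and are logarithmic in~$r$. Remark~\ref{r.variants} gives a stretched exponential bound, in probability, for this example.

The duality of planar conductors is due to Keller~\cite{Keller}, Matheron~\cite{Matheron} and Dykhne~\cite{Dykhne}. It gives the geometric mean exactly when the centered log-conductivity is symmetric in law, which corresponds to $h=0$ in~\eqref{e.Lichtenecker}. Heuristic derivations of the geometric mean without this symmetry, by renormalization or by successive mixing, appear in~\cite{Noetinger,Bulgadaev}.

The closest rigorous results concern the conductances $e^{\gamma\phi}$, that is, linear~$F$. Biskup, Ding and Goswami~\cite{BDG} used duality and Gaussian concentration to prove subpolynomial bounds on the resistance. At weak disorder, Armstrong, Bou-Rabee and Kuusi~\cite{ABK2} constructed the scaling limit of the associated diffusion and computed its effective diffusivity in the plane by duality. Those media are self-dual in law. Traces and level sets are not, and we can use duality only locally, after conditioning on the coarse scales.

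The technique of adding independent layers in turn, with sensitivity estimates normalized by the current effective medium and not by the ellipticity constants, is that of~\cite{ABK1,ABK2}. The analytic dependence of the conductance on the coefficient goes back to~\cite{Bergman,GP}, and local comparisons like Lemma~\ref{l.sens}(iii) appear in~\cite{GO}. The telescoping over $j$ is a form of Lindeberg's method. The new ingredient is the use of mixed differences to remove the need for scale separation (Proposition~\ref{p.nogap}).

\subsection{Notation}

The constants $c,C\in(0,\infty)$ are absolute unless otherwise indicated, and may change from line to line. We always assume that $N$ is large, depending on~$\delta$. Distances are in the $\ell^\infty$ norm unless they are called Euclidean. To the lattice rectangle $D$ we associate
\[
U:=(0,W)\times(-\tfrac12,H+\tfrac12)\subseteq\R^2.
\]
A coefficient defined on the lattice is extended to be constant on each cell $x+\square$, where $\square:=[-\frac12,\frac12)^2$.

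\section{Deterministic estimates}\label{s.det}

For $\psi\in L^\infty(U)$, we define
\[
\cC(\psi):=\min\biggl\{\int_Ue^\psi|\nabla u|^2:u\in H^1(U),\ u(0,\cdot)=0,\ u(W,\cdot)=1\biggr\},
\qquad L(\psi):=\log\cC(\psi).
\]
We denote the minimizer by $u_\psi$. The \emph{energy measure} is the probability measure
\[
d\mu_\psi:=\cC(\psi)^{-1}e^\psi|\nabla u_\psi|^2\,dx.
\]
Let $\cC^\perp$ be the conductance between the top and bottom sides of~$U$. We recall the duality identity
\begin{equation}\label{e.duality}
\cC(\psi)\,\cC^\perp(-\psi)=1.
\end{equation}
Indeed, the stream function of the current $e^\psi\nabla u_\psi$ solves the top-to-bottom problem with coefficient $e^{-\psi}$, and its potential drop and its energy are both equal to $\cC(\psi)$.

\subsection{Sensitivity estimates}

\begin{lemma}[Sensitivity of the conductance]\label{l.sens}
Let $\psi,w\in L^\infty(U)$.
\begin{enumerate}
\item[(i)] We have $|L(\psi+w)-L(\psi)|\leq\|w\|_\infty$ and
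\begin{equation}\label{e.firstorder}
\biggl|L(\psi+w)-L(\psi)-\int w\,d\mu_\psi\biggr|\leq\int w^2e^{|w|}\,d\mu_\psi.
\end{equation}
The same bounds hold for $\log\cC_D$, with the energy measure on edges.
\item[(ii)] The map $w\mapsto L(\psi+w)-L(\psi)$ extends holomorphically to complex-valued $w$ with $\|w\|_\infty<\frac14$, and the extension is bounded by one.
\item[(iii)] If $\|w\|_\infty\leq\frac14$, then $\|\mu_{\psi+w}-\mu_\psi\|_{\mathrm{TV}}\leq C\|w\|_\infty$. If in addition $w$ vanishes outside a set~$V$, then $\mu_{\psi+w}(V)\leq C\mu_\psi(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first observe that
\[
\Bigl(\int e^{-w}\,d\mu_\psi\Bigr)^{-1}\leq\frac{\cC(\psi+w)}{\cC(\psi)}\leq\int e^w\,d\mu_\psi.
\]
For the upper bound, use $u_\psi$ as a competitor. For the lower bound, apply the Cauchy--Schwarz inequality to $\cC(\psi)=\int e^\psi\nabla u_\psi\cdot\nabla u_{\psi+w}$. Statement~(i) follows, using $\log x\leq x-1$ and $|e^x-1-x|\leq x^2e^{|x|}$. The proof on a network is identical.

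Next, let $\Pi$ be the orthogonal projection in $L^2(U,e^\psi dx;\mathbb C^2)$ onto the gradients of $H^1$ functions vanishing on the left and right sides. Set
\[
\gamma:=e^w-1,\qquad g:=\cC(\psi)^{-1/2}\nabla u_\psi,\qquad g':=\cC(\psi)^{-1/2}\nabla u_{\psi+w}.
\]
Then $\|g\|=1$, and $\|\gamma\|_\infty\leq\frac3{10}$ if $\|w\|_\infty\leq\frac14$. We have $\Pi g=0$, $\Pi((1+\gamma)g')=0$ and $\Pi(g'-g)=g'-g$. Therefore
\begin{equation}\label{e.resolvent}
g'=g-\Pi(\gamma g')\qquad\text{and}\qquad\frac{\cC(\psi+w)}{\cC(\psi)}=\langle g,(1+\gamma)g'\rangle=1+\bigl\langle g,\gamma(1+\Pi\gamma)^{-1}g\bigr\rangle,
\end{equation}
where the inner product is linear in its second argument. The last term is holomorphic in complex $w$ and has modulus at most~$\frac37$. Taking the logarithm gives~(ii).

The first identity in~\eqref{e.resolvent} gives $\|g'-g\|\leq C\|w\|_\infty$. If $w$ vanishes outside~$V$, it also gives $\|\indc_Vg'\|\leq\|\indc_Vg\|+\frac3{10}\|\indc_Vg'\|$. Both statements of~(iii) follow, since
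\[
d\mu_\psi=|g|^2e^\psi\,dx\qquad\text{and}\qquad d\mu_{\psi+w}=e^{w+L(\psi)-L(\psi+w)}|g'|^2e^\psi\,dx.\qedhere
\]
\end{proof}

\begin{lemma}[Mixed differences]\label{l.mixed}
Let $p\geq1$ and $\psi,w_1,\dots,w_p\in L^\infty(U)$, with $\|w_i\|_\infty\leq(13p)^{-1}$ for each~$i$. Then
\[
\biggl|\sum_{I\subseteq\{1,\dots,p\}}(-1)^{|I|}L\Bigl(\psi+\sum_{i\in I}w_i\Bigr)\biggr|\leq2^{-p}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l.sens}(ii), the function $z\mapsto L(\psi+\sum_iz_iw_i)-L(\psi)$ is holomorphic and bounded by one near the polydisc $\{\max_i|z_i|\leq3\}$. Its Taylor coefficient of multi-index $\mathbf m$ is thus at most $3^{-|\mathbf m|}$ in modulus. Up to sign, the alternating sum is the sum of those coefficients for which every entry of $\mathbf m$ is at least one. It is therefore bounded by $(\sum_{m\geq1}3^{-m})^p=2^{-p}$.
\end{proof}

\subsection{Slowly varying coefficients}

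We say that a function $b$ on $U$ is \emph{$(\eta,R)$-flat} if $|b(x)-b(y)|\leq\eta$ whenever $\dist(x,y)\leq R$.

\begin{lemma}[Piecewise constant approximation]\label{l.flat}
Let $\eta\in(0,\frac1{10}]$ and $R\leq\min\{W,H\}$, and let $b$ be $(\eta,R)$-flat. Fix a grid of squares of side $\ell\leq\eta R$. Let $P$ equal the average of $\nabla u_b$ on each grid square contained in~$U$, and let $P=0$ on the rest of~$U$. Then
\[
\int_Ue^b|\nabla u_b-P|^2\leq C\eta\,\cC(b).
\]
\end{lemma}

\begin{proof}
Extend $b$ to $\R^2$ by even reflection in the sides of~$U$. Extend $u:=u_b$ by even reflection in the horizontal sides, and by odd reflection about its boundary value in the vertical sides. Then $\nabla\cdot e^b\nabla u=0$ in $\R^2$, and $b$ remains $(\eta,R)$-flat.

Let $V$ be a square of side $R/10$ meeting~$U$, and write $mV$ for the concentric square $m$ times as large. Let $\bar u$ be the harmonic function in $10V$ with the boundary values of~$u$. On $10V$, the coefficient $e^b$ is within a factor $e^\eta$ of a constant. Testing both equations with $u-\bar u$, and using interior estimates for~$\bar u$, we get
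\[
\int_{10V}|\nabla u-\nabla\bar u|^2\leq C\eta^2\int_{10V}|\nabla u|^2,
\qquad
\sup_{3V}\bigl(|\nabla\bar u|^2+R^2|\nabla^2\bar u|^2\bigr)\leq\frac C{R^2}\int_{10V}|\nabla u|^2.
\]
The grid squares meeting $V$ lie in $3V$. The part of $U\cap V$ not covered by grid squares contained in $U$ has area at most $C\ell R$. Hence
\[
\int_{U\cap V}|\nabla u-P|^2\leq C\Bigl(\eta^2+\frac{\ell^2}{R^2}+\frac\ell R\Bigr)\int_{10V}|\nabla u|^2.
\]
We insert the weight $e^b$ and sum over a tiling by such squares~$V$. The squares $10V$ have bounded overlap and lie in a bounded number of reflected copies of~$U$, so the lemma follows.
\end{proof}

\begin{lemma}[Comparison with the lattice]\label{l.lattice}
Let $\psi:D\to\R$ satisfy $|\psi(x)-\psi(y)|\leq\eta$ for $x\sim y$, and let $\log a_{xy}$ lie between $\psi(x)$ and $\psi(y)$. Then $|\log\cC_D(a)-L(\psi)|\leq C\eta$.
\end{lemma}

\begin{proof}
Within distance two of an edge $xy$, the coefficient $e^\psi$ agrees with $a_{xy}$ up to a factor $e^{C\eta}$.

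Given a competitor $f$ on~$D$, interpolate it bilinearly on each unit square, and extend it to the top and bottom strips of $U$ as a function of the first coordinate alone. By convexity, the Dirichlet integral counts the squared increment of $f$ along each edge with weight at most one. Thus $\cC(\psi)\leq e^{C\eta}\cC_D(a)$.

Conversely, reflect $u:=u_\psi$ as in the previous proof and let $f(x)$ be its average over $x+\square$. Then $f$ has the required boundary values. By Jensen's inequality,
\[
(f(x+e_i)-f(x))^2\leq\int\omega_{x,i}|\partial_iu|^2,\qquad\text{where}\quad\omega_{x,i}:=\int_0^1\indc_{x+\tau e_i+\square}\,d\tau.
\]
Note that $\sum_{x\in\Z^2}\omega_{x,i}=1$. Vertical edges in the two extreme columns carry no energy. Among the other edges of~$D$, only the horizontal ones touching these columns have weights extending outside~$U$. Reflection maps the outer part of such a weight onto part of the weight of the mirror edge, which is not in~$D$. Summing over the edges gives $\cC_D(a)\leq e^{C\eta}\cC(\psi)$.
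\end{proof}

\section{Renormalization of the conductance}\label{s.RG}

In this section we prove Theorem~\ref{t.mixing}. We begin with the effect of a fine field which is separated in scale from the rest of the medium.

\subsection{Duality at separated scales}

Let $r$ be a positive integer. We call a random field $\zeta:\Z^2\to[-1,1]$, extended to be constant on cells, \emph{symmetric with range~$r$} if
\begin{itemize}
\item its law is invariant under the automorphisms of $\Z^2$ and under $\zeta\mapsto-\zeta$;
\item its restrictions to subsets of $\R^2$ at Euclidean distance at least $r$ are independent.
\end{itemize}
For a square~$Q$, define the symmetric matrix $\mathbf a(Q;\zeta)$ by
\[
e\cdot\mathbf a(Q;\zeta)e:=\min_{\chi\in H^1_0(Q)}\frac1{|Q|}\int_Q\exp(\zeta)\,|e+\nabla\chi|^2,\qquad e\in\R^2.
\]
We use two known results. The first is the algebraic rate of homogenization for uniformly elliptic, stationary fields with finite range of dependence (\cite{AS}; see~\cite[Theorem~2.4]{AKM}). After rescaling by~$r$, it gives absolute constants $\alpha\in(0,\frac12]$ and $C$ such that $\E|\mathbf a(Q;\zeta)-\bar{\mathbf a}(\zeta)|\leq C3^{-\alpha m}$ for every square $Q$ of side $3^mr$ centered at a lattice point. Here $\bar{\mathbf a}(\zeta)$ is the homogenized matrix of $\exp(\zeta)$.

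The second is the Keller--Dykhne identity $\bar{\mathbf a}(-\zeta)=\bar{\mathbf a}(\zeta)/\det\bar{\mathbf a}(\zeta)$; see~\cite{Keller,Dykhne} and~\cite[Chapters~1 and~7]{JKO}. For a symmetric field, $\bar{\mathbf a}(\zeta)$ is scalar and equals $\bar{\mathbf a}(-\zeta)$, so it is the identity. Therefore
\begin{equation}\label{e.homog}
\E\bigl|\mathbf a(Q;\zeta)-\mathrm{Id}\bigr|\leq C3^{-\alpha m}.
\end{equation}

\begin{proposition}[A separated fine field is invisible]\label{p.gap}
Let $\eta\in(0,\frac1{10}]$ and $R\leq\min\{W,H\}$. Let $b$ and $s$ be deterministic $(\eta,R)$-flat functions with $|s|\leq1$, and let $\zeta$ be symmetric with range $r\leq\eta^2R$. Then
\[
\E\bigl|L(b+s\zeta)-L(b)\bigr|\leq C\eta^\alpha.
\]
\end{proposition}

\begin{proof}
Choose $m$ so that $\ell:=3^mr\in(\frac13\eta R,\eta R]$. Then $3^{-m}\leq3\eta$. Take a grid of squares of side $\ell$ centered at lattice points, and let $P$ be as in Lemma~\ref{l.flat}. For each grid square $Q\subseteq U$, let $s_Q$ be the value of $s$ at its center. The field $s_Q\zeta$ is symmetric with range~$r$. By~\eqref{e.homog}, the variable $X_Q:=|\mathbf a(Q;s_Q\zeta)-\mathrm{Id}|$ has mean at most $C\eta^\alpha$.

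Let $\chi_Q\in H^1_0(Q)$ be the minimizer defining $\mathbf a(Q;s_Q\zeta)$ for the vector $e=P|_Q$, and let $\chi:=\sum_Q\chi_Q$. By flatness and Jensen's inequality,
\[
\int_Qe^{b+s\zeta}|P+\nabla\chi|^2\leq e^{C\eta}(1+X_Q)\int_Qe^b|\nabla u_b|^2.
\]
We use $u_b+\chi$ as a competitor and write its gradient as $(\nabla u_b-P)+(P+\nabla\chi)$. The triangle inequality and Lemma~\ref{l.flat} give
\[
\Bigl(\frac{\cC(b+s\zeta)}{\cC(b)}\Bigr)^{1/2}\leq C\eta^{1/2}+e^{C\eta}\Bigl(1+\sum_QX_Q\,\mu_b(Q)\Bigr)^{1/2}.
\]
Since $\mu_b$ is deterministic, the positive part of $L(b+s\zeta)-L(b)$ has mean at most $C\eta^\alpha$. The same argument applies to $\cC^\perp$ with $(-b,-s)$ in place of $(b,s)$. By~\eqref{e.duality}, this bounds the negative part.
\end{proof}

\subsection{The layers of the free field}

With $\alpha$ as in~\eqref{e.homog}, we fix the parameters
\begin{equation}\label{e.params}
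M:=n^{16/\alpha},\qquad p:=\lceil2\log_2n\rceil,\qquad T:=(\log n)^2,\qquad B:=(p+1)T\leq C(\log n)^3.
\end{equation}
Here $M$ is the ratio between consecutive length scales, $p$ is the number of layers which will be switched on and off, and $T$ is the height at which they will be truncated. Let $J$ be the largest integer with $M^{J+2}\leq N$, and set $r_j:=M^{J+1-j}$ for $0\leq j\leq J$. Then
\[
J\leq\frac n{\log n},\qquad r_J=M,\qquad NM^{-2}<r_0\leq NM^{-1}.
\]

Let $q_t$ be the kernel of $e^{t\Delta}$ on $\T$, and let $\bar q_t:=q_t-N^{-2}$. Given independent standard Brownian motions $(\beta_t(y))_{y\in\T}$, we realize the free field as
\[
\phi(x)=\sum_y\int_0^\infty\bar q_{t/2}(x-y)\,d\beta_t(y).
\]
Let $\xi_0$ and $\xi_{J+1}$ be the contributions of the times $t\geq r_0^2$ and $t\leq r_J^2$, respectively. For $1\leq j\leq J$, set
\[
\xi_j(x):=\sum_{y:\,\dist(x,y)\leq nr_{j-1}}\int_{r_j^2}^{r_{j-1}^2}q_{t/2}(x-y)\,d\beta_t(y).
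\]
The layers $\xi_0,\dots,\xi_{J+1}$ are independent, stationary, centered Gaussian fields. We write
\[
\phi_j:=\xi_0+\dots+\xi_j,\qquad\cF_j:=\sigma(\xi_0,\dots,\xi_j),\qquad G_j:=\max_{x\sim y}|\xi_j(x)-\xi_j(y)|.
\]

The restrictions of the family $(\xi_i)_{j<i\leq J}$ to sets of sites at distance greater than $2nr_j$ are independent. Moreover, the $nr_0$-neighborhood of $D$ in $\Z^2$ embeds in the torus. On~$D$, we may therefore regard $\xi_1,\dots,\xi_J$ as restrictions of fields on~$\Z^2$, defined with the same kernels. The joint law of these fields is invariant under lattice automorphisms and under a change of sign.

\begin{lemma}[Layer estimates]\label{l.layers}
The following statements hold.
\begin{enumerate}
\item[(i)] We have $\E\|\phi-\phi_{J+1}\|_\infty\leq1$, and $\var[\xi_j(x)]\leq C\log n$ for $0\leq j\leq J+1$.
\item[(ii)] For $0\leq j\leq J$ and $\tau\geq1$, we have $\P[r_jG_j>\tau n]\leq\exp(-c\tau^2n^2)$.
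\item[(iii)] Let $0\leq k\leq J-p-1$, let $Q$ be a lattice square of side $\lceil nr_k\rceil$, and set
\[
Y_Q:=\max_{k<i\leq k+p+1}\ \max_{x\in Q}|\xi_i(x)|,\qquad Z_Q:=e^{Y_Q}\indc_{\{Y_Q>T\}}.
\]
Then $\E[Z_Q]\leq n^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} We estimate the truncation error. A coordinate $X$ of the walk generated by~$\Delta$ on~$\Z^2$, at a time at most $r^2/2$, satisfies $\E[e^{\vartheta X}]\leq e^{r^2\vartheta^2}$ for $|\vartheta|\leq1$. Taking $\vartheta=n/(2r)$, we get, for $r\geq n$ and $t\leq r^2$,
\[
\sum_{\dist(z,0)>nr}q_{t/2}(z)^2\leq\sum_{\dist(z,0)>nr}q_{t/2}(z)\leq4e^{-n^2/4}.
\]
The terms discarded by truncating the kernels thus have total variance at most $4r_0^2e^{-n^2/4}\leq N^{-4}$ at each site. Replacing $\bar q$ by $q$ in the layers $1,\dots,J$ adds a spatial constant of variance at most $r_0^2N^{-2}\leq M^{-2}$. By the Gaussian maximal inequality, $\E\|\phi-\phi_{J+1}\|_\infty\leq Cn^{1/2}M^{-1}\leq1$.

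\smallskip
\emph{Step 2.} We prove the rest of~(i), and~(ii). The eigenvalues of $-\Delta$ are $\omega(\mathbf k)=\sum_i|e^{\mathrm ik_i}-1|^2\geq c|\mathbf k|^2$, for $\mathbf k\in\frac{2\pi}N\Z^2\cap(-\pi,\pi]^2$. Hence
\[
\bar q_t(0)=N^{-2}\sum_{\mathbf k\neq0}e^{-t\omega(\mathbf k)}\leq C(1+t)^{-1}e^{-ct/N^2}.
\]
Integrating over the time interval of each layer gives $\var[\xi_j(x)]\leq C\log M\leq C\log n$. For $x\sim y$ and $j\leq J$, Step~1 and the same bound give
\[
\var[\xi_j(x)-\xi_j(y)]\leq\frac2{N^2}\sum_{\mathbf k\neq0}\int_{r_j^2}^\infty\omega(\mathbf k)e^{-t\omega(\mathbf k)}\,dt+CN^{-4}=2\bar q_{r_j^2}(0)+CN^{-4}\leq Cr_j^{-2}.
\]
A union bound over the $2e^{2n}$ edges gives~(ii).

\smallskip
\emph{Step 3.} We prove~(iii). For $k<i\leq k+p+1$, take a net in $Q$ of spacing $\lfloor r_i/n\rfloor$. It has at most $C(n^2M^{p+1})^2\leq\exp(C(\log n)^2)$ points. The maximum of $|\xi_i|$ on $Q$ exceeds its maximum on the net by at most $2r_iG_i/n$. By~(i), (ii) and a union bound, for every $\tau\geq T$,
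\[
\P[Y_Q>\tau]\leq\exp\Bigl(C(\log n)^2-\frac{c\tau^2}{\log n}\Bigr)\leq\exp(-c\tau\log n).
\]
Integrating this bound gives $\E[Z_Q]\leq\exp(-c(\log n)^3)\leq n^{-3}$.
\end{proof}

We now fix $F$ and $\lambda$ as in Theorem~\ref{t.mixing}, and write
\[
\ep:=\lambda n^{-1/2}\leq(\log n)^{-8},\qquad\kappa:=\lambda n^{-1}.
\]
By~\eqref{e.params}, for large $N$,
\begin{equation}\label{e.small}
\kappa B\leq\ep\qquad\text{and}\qquad\ep B\leq\tfrac1{100}.
\end{equation}
The running log-conductivities are
\[
\psi_j(x):=\E\bigl[F(\phi_{J+1}(x))\,\big|\,\cF_j\bigr]=F_j(\phi_j(x)),\qquad\text{where}\quad F_j(\tau):=\E\Bigl[F\Bigl(\tau+\sum_{i>j}\xi_i(0)\Bigr)\Bigr].
\]
By~\eqref{e.F}, we have $|F_j'|\leq\ep$ and $|F_j''|\leq\kappa$.

In the next two subsections we fix $j$ with $p\leq j\leq J-1$ and compare $L(\psi_j)$ with $L(\psi_{j+1})$. We linearize both media about the coarser index $k:=j-p$. Define
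\begin{equation}\label{e.linearized}
s:=F_k'(\phi_k),\qquad\zeta_l:=\max\{-T,\min\{\xi_l,T\}\},\qquad\widehat\psi_i:=\psi_k+s\sum_{l=k+1}^i\zeta_l,\quad i\in\{j,j+1\}.
\end{equation}
The fields $\psi_k$ and $s$ are $\cF_k$-measurable, and $\|\widehat\psi_i-\psi_k\|_\infty\leq\ep B$.

\subsection{Duality without scale separation}

\begin{proposition}[The next layer is invisible]\label{p.nogap}
We have $\E|L(\widehat\psi_{j+1})-L(\widehat\psi_j)|\leq Cn^{-2}$.
\end{proposition}

\begin{proof}
Let $I_*:=\{k+1,\dots,j\}$, a set with $p$ elements. For $I\subseteq I_*$, define
\[
\Gamma(I):=L\Bigl(\psi_k+s\sum_{l\in I}\zeta_l+s\zeta_{j+1}\Bigr)-L\Bigl(\psi_k+s\sum_{l\in I}\zeta_l\Bigr).
\]
The quantity to be estimated is $\Gamma(I_*)$.

\smallskip
\emph{Step 1.} We reduce to proper subsets. By~\eqref{e.small}, we have $\|s\zeta_l\|_\infty\leq\ep T\leq(13p)^{-1}$. We apply Lemma~\ref{l.mixed} with $w_l=s\zeta_l$ for $l\in I_*$, once with $\psi=\psi_k+s\zeta_{j+1}$ and once with $\psi=\psi_k$. This gives, for every realization,
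\begin{equation}\label{e.incexc}
|\Gamma(I_*)|\leq2^{1-p}+\sum_{I\subsetneq I_*}|\Gamma(I)|.
\end{equation}

\emph{Step 2.} We show that
\begin{equation}\label{e.proper}
\E|\Gamma(I)|\leq Cn^{-4}\qquad\text{for every }I\subsetneq I_*.
\end{equation}
Choose an index $g\in I_*\setminus I$ and split the layers at~$g$:
\[
b:=\psi_k+s\sum_{l\in I,\,l<g}\zeta_l,\qquad\zeta:=B^{-1}\sum_{l\in I,\,l>g}\zeta_l,\qquad\zeta':=\zeta+B^{-1}\zeta_{j+1}.
\]
Then $\Gamma(I)=L(b+Bs\zeta')-L(b+Bs\zeta)$. The functions $b$ and $Bs$ are $\cF_{g-1}$-measurable, and $|Bs|\leq1$. The fields $\zeta$ and $\zeta'$ are independent of $\cF_{g-1}$. Since truncation is an odd function, they are symmetric with range $r:=\lceil10nr_g\rceil$.

Let $\mathcal G\in\cF_{g-1}$ be the event that $G_l\leq n/r_l$ for every $l<g$. By Lemma~\ref{l.layers}(ii), it fails with probability at most $e^{-cn^2}$. On~$\mathcal G$, the increments of $b$ and $Bs$ along any edge are at most
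\[
(2\ep+\kappa B)\sum_{l<g}G_l\leq\frac n{r_{g-1}}.
\]
Both functions are therefore $(\eta,R)$-flat with
\[
\eta:=M^{-1/4}\qquad\text{and}\qquad R:=\frac{\eta\,r_{g-1}}{4n}.
\]
We have $R\leq N/M\leq\min\{W,H\}$ and, since $M\geq n^{32}$,
\[
\eta^2R=\frac{M^{1/4}r_g}{4n}\geq r.
\]
We may thus apply Proposition~\ref{p.gap}, conditionally on $\cF_{g-1}$, to each of $\zeta$ and~$\zeta'$. On~$\mathcal G$, this gives
\[
\E\bigl[|\Gamma(I)|\,\big|\,\cF_{g-1}\bigr]\leq CM^{-\alpha/4}=Cn^{-4}.
\]
Off $\mathcal G$ we use $|\Gamma(I)|\leq\ep T\leq1$. This proves~\eqref{e.proper}.

\smallskip
Since $n^2\leq2^p\leq2n^2$, the proposition follows from~\eqref{e.incexc} and~\eqref{e.proper}.
\end{proof}

\subsection{One step of the flow}

We next undo the linearization and the truncation. The energy measure can be very concentrated, so we must check that it gives little mass to the rare places where a layer exceeds~$T$.

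\begin{proposition}[One-step estimate]\label{p.step}
There exists an $\cF_{j+1}$-measurable random variable $m_j$, with $\E[m_j\,|\,\cF_j]=0$ and $\E[m_j^2]\leq C\kappa^2B^4$, such that
\[
\E\bigl|L(\psi_{j+1})-L(\psi_j)-m_j\bigr|\leq C\kappa\ep B^3.
\]
\end{proposition}

\begin{proof}
For $i\in\{j,j+1\}$, let $\rho_i:=\psi_i-\widehat\psi_i$. Partition the plane into squares $Q$ of side $\lceil nr_k\rceil$ which are unions of cells, and keep those which meet~$U$. Let $Y_Q$ and $Z_Q$ be as in Lemma~\ref{l.layers}(iii). They are independent of~$\cF_k$. We call $Q$ \emph{good} if $Y_Q\leq T$, and \emph{bad} otherwise.

\smallskip
\emph{Step 1.} We show that
\begin{equation}\label{e.rho}
|\rho_i|\leq2\kappa B^2\ \text{ on good squares},\qquad|\rho_i|+\rho_i^2e^{|\rho_i|}\leq Z_Q\ \text{ on a bad square }Q.
\end{equation}
Fix $x\in Q$. Write $\tau:=\phi_k(x)$ and $X:=\sum_{l=k+1}^i\xi_l(x)$, and let $\sigma^2$ be the variance of~$X$. By Lemma~\ref{l.layers}(i), $\sigma\leq C\log n\leq B$. Since $F_k$ is the convolution of $F_i$ with the law of~$X$,
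\[
|F_k-F_i|\leq\tfrac12\kappa\sigma^2\qquad\text{and}\qquad|F_k'-F_i'|\leq\kappa\sigma.
\]
On a good square no layer is truncated and $|X|\leq B$. Taylor's formula then gives
\[
|\rho_i(x)|=\bigl|F_i(\tau+X)-F_k(\tau)-F_k'(\tau)X\bigr|\leq\tfrac12\kappa(|X|+\sigma)^2\leq2\kappa B^2.
\]
On a bad square we use only the Lipschitz bound, which gives
\[
|\rho_i(x)|\leq\ep(|X|+\sigma+B)\leq3\ep(p+1)Y_Q\leq\tfrac13Y_Q.
\]
Since $y+y^2e^y\leq e^{3y}$ for $y\geq0$, this proves~\eqref{e.rho}.

\smallskip
\emph{Step 2.} We show that, for $\mu=\mu_{\psi_k}$ and for $\mu=\mu_{\widehat\psi_i}$,
\begin{equation}\label{e.bad}
\E\Bigl[\sum_QZ_Q\,\mu(Q)\Bigr]\leq Cn^{-3}.
\end{equation}
The first measure is independent of $Z_Q$, so the claim follows from Lemma~\ref{l.layers}(iii). For the second, let $\mu^Q$ be the energy measure of the log-conductivity which equals $\psi_k$ on $7Q$ and $\widehat\psi_i$ elsewhere. It depends only on $\cF_k$ and on the layers $\xi_{k+1},\dots,\xi_i$ outside~$7Q$. It is therefore independent of~$Z_Q$. Applying Lemma~\ref{l.sens}(iii) in both directions, we get
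\[
C^{-1}\mu(7Q)\leq\mu^Q(7Q)\leq C\mu(7Q).
\]
Consequently,
\[
\E\bigl[Z_Q\,\mu(Q)\bigr]\leq C\,\E[Z_Q]\,\E\bigl[\mu^Q(7Q)\bigr]\leq Cn^{-3}\,\E\bigl[\mu(7Q)\bigr].
\]
Since $\sum_Q\mu(7Q)\leq49$, this proves~\eqref{e.bad}.

\smallskip
\emph{Step 3.} The conclusion. By~\eqref{e.firstorder},
\[
\biggl|L(\psi_i)-L(\widehat\psi_i)-\int\rho_i\,d\mu_{\psi_k}\biggr|\leq\int\rho_i^2e^{|\rho_i|}\,d\mu_{\widehat\psi_i}+\int|\rho_i|\,d\bigl|\mu_{\widehat\psi_i}-\mu_{\psi_k}\bigr|.
\]
By~\eqref{e.rho} and the total variation bound in Lemma~\ref{l.sens}(iii), the good squares contribute at most $C\kappa^2B^4+C\kappa\ep B^3\leq C\kappa\ep B^3$ to the right side. By~\eqref{e.rho} and~\eqref{e.bad}, the bad squares contribute at most $Cn^{-3}$ in expectation.

We subtract the estimates for $i=j+1$ and $i=j$, apply Proposition~\ref{p.nogap}, and use $n^{-2}\leq\kappa\ep$. This gives the stated bound with
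\[
m_j:=\int(\rho_{j+1}-\rho_j)\,d\mu_{\psi_k}=\int(\psi_{j+1}-\psi_j-s\zeta_{j+1})\,d\mu_{\psi_k}.
\]
The last integrand has conditional mean zero given~$\cF_j$, and $\mu_{\psi_k}$ is $\cF_j$-measurable. Hence $\E[m_j\,|\,\cF_j]=0$. Finally, Jensen's inequality, \eqref{e.rho} and~\eqref{e.bad} give $\E[m_j^2]\leq C\kappa^2B^4+Cn^{-3}\leq C\kappa^2B^4$.
\end{proof}

\subsection{Summing over the scales: the proof of Theorem~\ref{t.mixing}}

\begin{proof}[Proof of Theorem~\ref{t.mixing}]
The conductance is monotone in~$a$. It therefore suffices to treat the cases in which $\log a_{xy}$ is always the maximum, or always the minimum, of $F(\phi(x))$ and $F(\phi(y))$. Fix one of these two rules, and let $a^{(j)}$ be the network obtained by applying it to~$\psi_j$. Note that $\psi_{J+1}=F(\phi_{J+1})$.

\smallskip
\emph{Step 1.} The coarsest layers. Let $\bar\psi:=\E[\psi_{J+1}(0)]$. By Lemma~\ref{l.layers}(i), we have $|\bar\psi-\E[F(\phi(0))]|\leq\ep$. The same lemma shows that $\phi_p(x)$ has standard deviation at most $C\log n$, and so
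\[
|\psi_p(x)-\bar\psi|\leq\ep\bigl(|\phi_p(x)|+C\log n\bigr).
\]
The constant log-conductivity $\bar\psi$ has a uniform energy measure, and $L(\bar\psi)=\bar\psi+\log\cC_D(1)$. Taking the expectation of~\eqref{e.firstorder}, we obtain
\begin{equation}\label{e.top}
\E\bigl|L(\psi_p)-\log\cC_D(1)-\E[F(\phi(0))]\bigr|\leq C\ep\log n.
\end{equation}

\emph{Step 2.} The intermediate layers. We sum Proposition~\ref{p.step} over $p\leq j\leq J-1$. The variables $m_j$ are orthogonal, $J\leq n/\log n$ and $B\leq C(\log n)^3$. Therefore
\begin{equation}\label{e.middle}
\E\bigl|L(\psi_J)-L(\psi_p)\bigr|\leq CJ\kappa\ep B^3+CJ^{1/2}\kappa B^2\leq C\lambda^2n^{-1/2}(\log n)^8.
\end{equation}

\emph{Step 3.} The finest layer. The increments of $\psi_J$ along edges are at most $\ep\sum_{j\leq J}G_j$. By Lemma~\ref{l.layers}(ii), this has mean at most $C\ep n/M\leq C\ep$. Lemma~\ref{l.lattice} thus gives
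\[
\E\bigl|\log\cC_D(a^{(J)})-L(\psi_J)\bigr|\leq C\ep.
\]
Next, we have
\[
\bigl|\log a^{(J+1)}_{xy}-\log a^{(J)}_{xy}\bigr|\leq\ep\bigl(|\xi_{J+1}(x)|+|\xi_{J+1}(y)|+C\log n\bigr).
\]
The right side is independent of the energy measure of $a^{(J)}$. The network version of~\eqref{e.firstorder} therefore gives
\[
\E\bigl|\log\cC_D(a^{(J+1)})-\log\cC_D(a^{(J)})\bigr|\leq C\ep\log n.
\]
Finally, $|\log\cC_D(a)-\log\cC_D(a^{(J+1)})|\leq\ep\|\phi-\phi_{J+1}\|_\infty$, which has mean at most~$\ep$. Combining these three bounds with~\eqref{e.top} and~\eqref{e.middle} yields~\eqref{e.mixing}.
\end{proof}

\section{Resistance of level sets and traces}\label{s.resistance}

\subsection{Level sets: the proof of Theorem~\ref{t.level}}

\begin{proof}[Proof of Theorem~\ref{t.level}]
\emph{Step 1.} We estimate the conductance of $\Lambda_h$ across one rectangle. Fix a smooth function $f:\R\to[0,c_0]$ which vanishes on $(-\infty,0]$ and equals $c_0>0$ on $[1,\infty)$. Set
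\[
\lambda:=\frac{e^{-h^2}n^{1/2}}{(\log n)^9}\qquad\text{and}\qquad F(\tau):=-\lambda f\bigl(-h-v^{-1/2}\tau\bigr).
\]
Since $v\geq cn$, condition~\eqref{e.F} holds once $f$ has been multiplied by a small absolute constant. Since $h^2\leq\frac18\log n$, the number $\lambda$ is in the range allowed by Theorem~\ref{t.mixing}, and $\lambda e^{-h^2}\geq n^{1/4}(\log n)^{-9}\to\infty$. We also have
\[
\E[F(\phi(0))]\leq-c_0\lambda\Phi(-h-1)\leq-3c_1\lambda e^{-h^2}
\]
for an absolute constant $c_1>0$.

Let $\log a_{xy}:=\min\{F(\phi(x)),F(\phi(y))\}$. Then $a_{xy}=1$ on the edges of~$\Lambda_h$, so the conductance of $\Lambda_h$ across a rectangle $D$ is at most $\cC_D(a)$. If the sides of $D$ lie in $[\delta N/20,N/2]$, then Theorem~\ref{t.mixing} and Markov's inequality give, for large~$N$,
\begin{equation}\label{e.rectangle}
\P\bigl[\log\cC_D(a)>-c_1\lambda e^{-h^2}\bigr]\leq\frac{C\lambda^2n^{-1/2}(\log n)^8}{\lambda e^{-h^2}}=\frac C{\log n}.
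\end{equation}
By symmetry, this also holds for translated and rotated rectangles.

\smallskip
\emph{Step 2.} We construct cutoff functions. Let $m:=\lfloor\delta N/10\rfloor$, and cover $\T$ by at most $C\delta^{-2}$ squares $z+[-m,m]^2$. For each center~$z$, consider the rectangle $z+[m,2m]\times[-2m,2m]$ and its three rotations about~$z$. By~\eqref{e.rectangle}, with probability at least $1-C(\delta)/\log n$, the conductance of $\Lambda_h$ between the long sides of each of these rectangles is at most $\exp(-c_1\lambda e^{-h^2})$. We work on this event.

In each rectangle take a minimizing potential with values in $[0,1]$, equal to one on the inner long side and to zero on the outer one. Extend it by one to the rest of $z+[-2m,2m]^2$. Let $f_z$ be the minimum of the four resulting functions. It equals one on $z+[-m,m]^2$ and vanishes on the boundary of $z+[-2m,2m]^2$, so we may extend it by zero. The energy of a minimum or maximum of finitely many functions is at most the sum of their energies. Hence
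\[
\cE_{\Lambda_h}(f_z)\leq4\exp\bigl(-c_1\lambda e^{-h^2}\bigr).
\]

Now let $\dist(A,A')\geq\delta N$, and take the maximum of $f_z$ over the centers $z$ for which $z+[-m,m]^2$ meets~$A'$. This function equals one on $A'$ and vanishes on~$A$, since $3m<\delta N$. Therefore
\[
\mathsf R_\delta(\Lambda_h)\geq c\delta^2\exp\bigl(c_1\lambda e^{-h^2}\bigr)\geq\exp\bigl(\tfrac12c_1\lambda e^{-h^2}\bigr)
\]
for large $N$. This is the stated bound.
\end{proof}

\subsection{Traces: the proof of Theorem~\ref{t.trace}}

Run the walk from $0\in\T$ in continuous time, with unit exponential holding times. Its local time at $x$ is one quarter of the time it has spent at~$x$. For $\ell>0$, let $\tau_\ell$ be the first time at which the local time at $0$ reaches~$\ell$, and let $\mathcal L(x)$ be the local time at $x$ at time~$\tau_\ell$. Let $\phi^0:=\phi-\phi(0)$ be the free field pinned at the origin, taken independent of the walk.

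We use two known results. The generalized second Ray--Knight theorem~\cite{EKMRS} states that
\begin{equation}\label{e.RK}
\mathcal L+\tfrac12(\phi^0)^2\quad\text{has the same law as}\quad\tfrac12\bigl(\phi^0+\sqrt{2\ell}\bigr)^2.
\end{equation}
The domination theorem of Lupu~\cite{Lupu} and Zhai~\cite[Theorem~3.1]{Zhai} states that the field
\begin{equation}\label{e.domination}
\sqrt{2\mathcal L}\quad\text{is stochastically dominated by}\quad\max\bigl\{\phi^0+\sqrt{2\ell},0\bigr\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.trace}]
Let $K\geq\max\{t,1\}$, and set $\ell:=Kn$ and $h:=2(2\ell/v)^{1/2}$, so that $h^2\leq CK$.

Comparing means and variances in~\eqref{e.RK} gives
\[
\E[\mathcal L(x)]=\ell\qquad\text{and}\qquad\var[\mathcal L(x)]=2\ell\var[\phi^0(x)]\leq C\ell n.
\]
Since $\tau_\ell=4\sum_x\mathcal L(x)$, Chebyshev's inequality yields $\P[\tau_\ell\leq2KN^2n]\leq C/K$. The number of jumps by time $2KN^2n$ is Poisson, and is at least $KN^2n$ except with probability $C/K$. Thus $S_t\subseteq\{\mathcal L>0\}$ with probability at least $1-C/K$.

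By~\eqref{e.domination}, the set $\{\mathcal L>0\}$ is stochastically dominated by $\{\phi>\phi(0)-\sqrt{2\ell}\}$. The latter is contained in $\Lambda_h$ unless $\phi(0)<-\sqrt{2\ell}$, which has probability at most $C/K$. Since $\mathsf R_\delta$ is decreasing, we conclude that, for every $y>0$,
\begin{equation}\label{e.transfer}
\P\bigl[\mathsf R_\delta(S_t)<y\bigr]\leq\P\bigl[\mathsf R_\delta(\Lambda_h)<y\bigr]+\frac CK.
\end{equation}

To prove~\eqref{e.trace}, fix $K$. Then $ce^{-2h^2}\geq(\log n)^{-1}$ for large~$N$. We apply Theorem~\ref{t.level} in~\eqref{e.transfer}, and send first $N$ and then $K$ to infinity. To prove~\eqref{e.trace.two}, choose $K=K_N\geq t$ with $K_N\to\infty$ and $K_N=o(\log n)$. Then $h^2=o(\log n)$, so Theorem~\ref{t.level} applies with $e^{-2h^2}=n^{-o(1)}$.
\end{proof}

\begin{remark}[Proof of~\eqref{e.frozen}]\label{r.walk}
The walk $Y$ is reversible for the counting measure on~$S$. By the spectral theorem,
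\[
\sum_{x\in S}\mathbf E^S_x\bigl[(f(Y_\tau)-f(x))^2\bigr]\leq2\tau\,\cE_S(f).
\]
Cover $\T$ by $C\delta^{-2}$ squares $A$ of diameter at most $\delta N$. For each of them, let $f$ be a minimizing potential between $A$ and $A':=\{x:\dist(x,A)\geq\delta N\}$. If $x\in A$ and $\dist(Y_\tau,x)\geq2\delta N$, then $f(Y_\tau)-f(x)=1$. Summing over the squares gives~\eqref{e.frozen}.
\end{remark}

\begin{remark}[Other boundary conditions]\label{r.variants}
Consider the walk on $\Z^2$ stopped on leaving the Euclidean ball of integer radius~$r$, and let $N:=10r$. The exit time has mean $O(r^2)$, so with probability tending to one the trace embeds in~$S_1$. By~\eqref{e.trace}, its resistance between the origin and distance $r/2$ is at least $\exp((\log r)^{1/2-o(1)})$, with probability tending to one.

Next, let $V\subseteq\T\setminus\{0\}$ be a square of side $\lfloor N/2\rfloor$, and let $V'$ be the concentric square of half the size. By the Markov property, $\phi^0=\phi^V+\varphi$ on~$V$, where $\phi^V$ is the free field with zero boundary values and $\varphi$ is an independent harmonic function. The mean value inequality gives $\E\max_{V'}|\varphi|\leq C\sqrt v$. Hence, for $h'>h$,
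\[
\P\bigl[\{\phi^V\geq-h\sqrt v\}\cap V'\subseteq\Lambda_{h'}\bigr]\geq1-\frac C{h'-h}.
\]
By Theorem~\ref{t.level}, the bound~\eqref{e.trace} also holds for $\{\phi^V\geq-h\sqrt v\}\cap V'$, for every fixed~$h$.
\end{remark}

\end{document}
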